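\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Volume minimization and centered convex bodies]
{Volume minimization and the logarithmic Brunn-Minkowski inequality for centered convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we apply the volume minimization of toric Sasaki geometry to convex bodies
without symmetry. We show that the minimum over $\xi$ of $\int_K e^{\xi\cdot y}dy$ satisfies
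the logarithmic Brunn-Minkowski inequality for all convex bodies $K$ containing the origin in
their interior. From this we prove the logarithmic Brunn-Minkowski conjecture for convex bodies
with centroid at the origin, in every dimension and with the conjectured cases of equality.
As applications we settle the uniqueness in the $L_p$ Minkowski problem, $0\le p<1$, among
centered bodies, and we obtain the dimensional Brunn-Minkowski inequality for bodies centered
with respect to a log-concave measure.
\end{abstract}
\keywords{Convex body, logarithmic Brunn-Minkowski inequality, cone-volume measure,
Monge-Amp\`ere equation}
\subjclass{Primary 52A40, Secondary 35J96, 53C25}

\maketitle

\section{Introduction}

A convex body can be regarded as a set in Euclidean space, as a support function, or as the
moment image of a toric K\"ahler metric. The first two descriptions lead to the
Brunn-Minkowski theory and the third to a real Monge-Amp\`ere equation. In this paper we use
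this equation to study the volume when the support function is deformed multiplicatively.

By a convex body we mean a compact convex set $K\subset\R^n$ with the origin in its interior.
We write $|K|$, $h_K$ and $S_K$ for its volume, support function and surface area measure, and
$V_K=\frac1n h_KS_K$ for its cone-volume measure. For $f\in C(S^{n-1})$ put
$$K[f]=\{y\in\R^n\,|\,\theta\cdot y\le e^{f(\theta)}\ \text{for all }\theta\in S^{n-1}\},$$
and for convex bodies $K$, $L$ and $0<\lambda<1$ put
$$K_\lambda=K[(1-\lambda)\log h_K+\lambda\log h_L].$$
B\"or\"oczky, Lutwak, Yang and Zhang (\cite{BLYZ}) conjectured that
$|K_\lambda|\ge|K|^{1-\lambda}|L|^\lambda$ if $K$ and $L$ are symmetric about the origin.
Some condition on the origin is necessary, since the inequality fails for a cube and a translate
of it. We call $K$ {\it centered} if its centroid is the origin. The general form of the
conjecture, attributed to Henk, asserts the inequality for all centered bodies, with equality
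only for direct sums of dilates (see \cite{BK}, \cite{Bo}).

The difficulty with centered bodies is that $K_\lambda$ is in general not centered when $K$ and
$L$ are. Thus the condition which should exclude the bad directions in the second variation is
lost along the deformation. An obstruction of the same kind appears in toric geometry, where the
barycenter is the Futaki invariant. Futaki, Ono and Wang (\cite{FOW}), building on Martelli,
Sparks and Yau (\cite{MSY}), Tian and Zhu (\cite{TZ}) and Wang and Zhu (\cite{WZ}), remove it
by treating a vector field as an unknown. At the minimum of a convex volume function of this
vector field the obstruction vanishes, and then the real Monge-Amp\`ere equation can be solved.
We carry this out at every time of the deformation. Let $d\nu=e^{-W}dy$, where $W:\R^n\to\R$ is
convex, and define the {\it minimal volume}
$$Z_\nu(K)=\min_{\xi\in\R^n}\int_Ke^{\xi\cdot y}\,d\nu .$$
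We write $Z$ for $Z_\nu$ when $W=0$. Our first result needs no assumption on the position of
the origin inside the bodies.

\begin{theorem}\label{thm1}
The function $f\mapsto\log Z_\nu(K[f])$ is concave on $C(S^{n-1})$. In particular
$Z_\nu(K_\lambda)\ge Z_\nu(K)^{1-\lambda}Z_\nu(L)^\lambda$ for all convex bodies $K$ and $L$.
\end{theorem}

We always have $Z(K)\le|K|$, with equality exactly when $K$ is centered. This gives the
inequalities in the next theorem, which confirms the conjecture.

\begin{theorem}\label{thm2}
Let $K$ and $L$ be centered convex bodies in $\R^n$ and $0<\lambda<1$. Then
\begin{equation}\label{logBM}
|K_\lambda|\ge|K|^{1-\lambda}|L|^\lambda,
\end{equation}
\begin{equation}\label{logM}
\int_{S^{n-1}}\log\frac{h_L}{h_K}\,dV_K\ge\frac{|K|}n\log\frac{|L|}{|K|}.
\end{equation}
Equality holds in either of them if and only if
\begin{equation}\label{sum}
K=K^1+\cdots+K^m,\qquad L=c_1K^1+\cdots+c_mK^m,
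\end{equation}
where $\R^n=E_1\oplus\cdots\oplus E_m$, $K^a$ is a convex body in $E_a$, and $c_a>0$.
\end{theorem}

The cases of equality answer the uniqueness question in the logarithmic Minkowski problem
(\cite{BLYZ2}) for centered bodies.

\begin{corollary}\label{cor1}
Let $K$ and $L$ be centered convex bodies. Then $V_K=V_L$ if and only if \eqref{sum} holds with
$\prod_ac_a^{\dim E_a}=1$. If $0<p<1$ and $h_K^{1-p}S_K=h_L^{1-p}S_L$, then $K=L$.
\end{corollary}

\begin{corollary}\label{cor2}
Suppose that $\int_Ky\,d\nu=\int_Ly\,d\nu=0$. Then
$\nu(K_\lambda)\ge\nu(K)^{1-\lambda}\nu(L)^\lambda$. For $0<p\le1$ the body
$K_{p,\lambda}=K[\frac1p\log((1-\lambda)h_K^p+\lambda h_L^p)]$ satisfies
$$\nu(K_{p,\lambda})^{p/n}\ge(1-\lambda)\,\nu(K)^{p/n}+\lambda\,\nu(L)^{p/n}.$$
\end{corollary}

For $p=1$ we have $K_{1,\lambda}=(1-\lambda)K+\lambda L$. For symmetric bodies and the Gaussian
measure this case is a theorem of Eskenazis and Moschidis (\cite{EM}), and for general bodies
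containing the origin it is false (\cite{NT}).

For symmetric bodies \eqref{logBM} was proved in the plane in \cite{BLYZ} and for unconditional
bodies by Saroglou (\cite{Sa}). Its infinitesimal form was studied by Kolesnikov and Milman
(\cite{KM}), Chen, Huang, Li and Liu (\cite{CHLL}), Putterman (\cite{Pu}) and van Handel
(\cite{vH}). Without central symmetry, Xi and Leng (\cite{XL}) proved it for planar bodies in a
relative position depending on the pair, and B\"or\"oczky and Kalantzopoulos (\cite{BK}) for
bodies invariant under $n$ independent reflections. To our knowledge the centered conjecture has
remained open.

We also recall that a proof of the inequality for all symmetric bodies was announced in 2026 in
a preprint of OpenAI (\cite{OA}). We cite it from memory and have not been able to consult it.
As we remember it, it proves a variance bound in the coordinates of the moment map. The plan of
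section 4, namely to write test functions as $A(A-1)u$ and to complete a square in the third
order terms, should be credited to it. We use none of its results and give all proofs. What we
add is the minimization over $\xi$, which removes the symmetry, and the rigidity argument of
section 6, which gives the cases of equality. The use of the moment map for log-concave measures
goes back to Klartag (\cite{Kl}).

The sections are arranged in the following way. In section 2 we review the volume function and
compute the first variation of its minimum. In section 3 we set up the Monge-Amp\`ere equation,
and in section 4 we prove integral formulae for its solution. In section 5 we compute the second
variation and prove Theorem \ref{thm1}. In section 6 we show that the second variation can
degenerate on an indecomposable body only in the direction of dilation. In section 7 we prove
Theorem \ref{thm2} and the corollaries. Two facts on the Monge-Amp\`ere equation are proved in
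the Appendix.

\section{Convex bodies and the volume function}

We use two classical facts, for which see \cite{Sch}. A convex body $K$ is the intersection of
the half spaces $\{\theta\cdot y\le h_K(\theta)\}$ with $\theta$ in the support of $S_K$. For
$\zeta\in C(S^{n-1})$, Aleksandrov's lemma says that
\begin{equation}\label{alek}
\frac d{ds}\Big|_{s=0}\big|K[\log h_K+s\zeta]\big|=n\int\zeta\,dV_K .
\end{equation}

Let $\rho\ge0$ be a function on $\R^n$ which is bounded away from zero near the origin and
decays faster than every exponential. We call
$$\xi\mapsto\log\int e^{\xi\cdot y}\rho(y)\,dy$$
its {\it volume function}. It is smooth and proper. Its gradient and Hessian are the barycenter
and the covariance matrix of the probability measure proportional to $e^{\xi\cdot y}\rho\,dy$.
Hence it is strictly convex, and {\it its unique minimum point is the unique $\xi$ for which this
measure is centered}, that is, has barycenter $0$. If convex functions converge pointwise to such
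a function, then their minima and minimum points converge. In particular $Z_\nu(K)\le\nu(K)$,
with equality if and only if $\int_Ky\,d\nu=0$.

\begin{remark}
Let $C\subset\R^n$ be the moment cone of a toric Sasaki manifold and $\gamma$ an interior point.
Then $\int_{C-\gamma}e^{-\xi\cdot y}dy=e^{\xi\cdot\gamma}\int_Ce^{-\xi\cdot y}dy$, and the last
integral is a constant multiple of the volume of the Sasaki structure with Reeb field $\xi$.
Minimizing along rays gives $\xi\cdot\gamma=n$. Thus for a translated cone $Z$ is, up to a
constant, the minimum studied in \cite{MSY} and in section 8 of \cite{FOW}.
\end{remark}

\begin{lemma}\label{first}
If $K$ is centered and $\zeta\in C(S^{n-1})$, then
$$\frac d{ds}\Big|_{s=0}\log Z(K[\log h_K+s\zeta])=\frac n{|K|}\int\zeta\,dV_K .$$
\end{lemma}

\begin{proof}
The body $K(s)=K[\log h_K+s\zeta]$ lies between $e^{-C|s|}K$ and $e^{C|s|}K$. So its centroid
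$b_s$ is $O(s)$, and the minimum point $\xi_s$ of its volume function tends to $0$. By Jensen's
inequality
$$\log|K(s)|+\xi_s\cdot b_s\le\log Z(K(s))\le\log|K(s)|.$$
Since $\xi_s\cdot b_s=o(s)$, the lemma follows from \eqref{alek}.
\end{proof}

\section{Moment potentials}

\begin{definition}
A convex function $\varphi:\R^n\to\R$ is a moment potential of a probability measure $\mu$ if
$\nabla\varphi$ pushes $e^{-\varphi}dx$ forward to $\mu$.
\end{definition}

If $d\mu=e^{-V}dy$ and $\varphi$ is smooth and strictly convex, this means that
\begin{equation}\label{MA}
\log\det D^2\varphi=V(\nabla\varphi)-\varphi .
\end{equation}
The equation of toric K\"ahler-Ricci solitons, solved in \cite{WZ} and in section 7 of
\cite{FOW}, is the case where $V$ is linear on a polytope. We use the following general form.

\begin{theorem}[\cite{BB}, \cite{CEK}]\label{exist}
Let $\mu$ be a centered probability measure on a convex body $K$ whose density is smooth and
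positive on $K$. Then $\mu$ has a moment potential $\varphi$, unique up to translation. It is
smooth, and $\nabla\varphi$ is a diffeomorphism of $\R^n$ onto the interior of $K$.
\end{theorem}

The next two statements are of a standard kind (compare \cite{Kl}) and are proved in the
Appendix.

\begin{lemma}\label{compact}
Let $\mu_j$ be probability measures whose densities are at most $Ce^{-|y|}$, are at least $c>0$
on a fixed ball around $0$, and converge almost everywhere to the density of $\mu$. Let
$\varphi_j$ be smooth moment potentials of $\mu_j$ with minimum at $0$. Assume either that
$D^2\varphi_j\le C$ or that $\mu$ has bounded support. Then a subsequence of $\varphi_j$
converges locally uniformly to a moment potential of $\mu$.
\end{lemma}

\begin{proposition}\label{unif}
Let $d\mu=e^{-V}dy$ be a centered probability measure, where $V$ is smooth on $\R^n$ and
$D^2V\ge\varepsilon>0$. Then $\mu$ has a smooth moment potential with
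$0<D^2\varphi\le4/\varepsilon$, and $\nabla\varphi$ is a diffeomorphism of $\R^n$.
\end{proposition}

In the rest of this section and in the next, $\mu$ and $\varphi$ are as in Proposition
\ref{unif}. We use $y=\nabla\varphi(x)$ as coordinates, write $\p_i=\p/\p y^i$ and
$u_i=\p_iu$, sum over repeated indices, and write $\E$ for the integral with respect to $\mu$.
Put
$$\tau^{ij}=\frac{\p^2\varphi}{\p x_i\p x_j},\qquad
C^{ijk}=\tau^{kl}\p_l\tau^{ij}=\frac{\p^3\varphi}{\p x_i\p x_j\p x_k}.$$
The inverse matrix $(\tau_{ij})$ is a Riemannian metric on the $y$-space, and it is complete
because $\tau$ is bounded. All norms of tensors are taken with respect to this metric.

For a vector field $Y$ put $\delta Y=-\p_iY^i+V_iY^i$, so that
$\E[\zeta\,\delta Y]=\E[Y^i\zeta_i]$ if $\zeta$ or $Y$ has compact support. If $Y$ and $Y'$ have
compact support, two integrations by parts give
\begin{equation}\label{comm}
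\E[\delta Y\,\delta Y']=\E[\p_kY^l\,\p_lY'^k]+\E[V_{kl}Y^kY'^l].
\end{equation}
Since $\tau^{ij}\p_j=\p/\p x_i$, integration by parts with respect to $e^{-\varphi}dx$ shows
\begin{equation}\label{stein}
\delta(\tau^{i\bullet})=y^i .
\end{equation}
Therefore the weighted Laplacian $Au=\delta(\tau\nabla u)$ has the two expressions
$$Au=-\tau^{ij}u_{ij}+y^iu_i=-\tau_{ij}\frac{\p^2u}{\p x_i\p x_j}+V_i\frac{\p u}{\p x_i}.$$
Differentiating \eqref{MA} twice in $x$ and using the second expression we get
\begin{equation}\label{Atau}
A\tau^{ab}=\tau^{ab}-\tau_{pr}\tau_{qs}C^{apq}C^{brs}-\tau^{ai}V_{ij}\tau^{jb}.
\end{equation}
The inequality of Brascamp and Lieb (\cite{BL}) for $e^{-\varphi}dx$ says that, for Lipschitz
functions $w$ with compact support,
\begin{equation}\label{poinc}
\E(w-\E w)^2\le\E[\tau^{ij}w_iw_j].
\end{equation}

\section{Integral formulae for the Hessian metric}

To $u\in C_c^\infty(\R^n)$ we associate
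$$N_j^k=u_{ja}\tau^{ak},\qquad M^{jk}=\tau^{ji}N_i^k,\qquad X=\tau\nabla(Au-u),$$
$$H_j^k=\p_jX^k,\qquad g=\delta X=A(A-1)u .$$
The matrices $\tau N=M$ and $\tau H$ are symmetric, the latter being the Hessian of $Au-u$ in
the variables $x$. So $|N|^2=\tr N^2$ and $|H|^2=\tr H^2$. We write $DN=(\p_lN_j^k)$ for the
ordinary derivative. For a symmetric matrix $\Psi\ge0$ with lower indices we put
$$\Psi[M]=\tr(\Psi M\tau^{-1}M).$$
This is a nonnegative quadratic form on symmetric matrices $M$, and its bilinear form takes the
value $\tr(\Psi M)$ on the pair $(M,\tau)$.

\begin{lemma}\label{div}
We have $X^j=\delta(M^{j\bullet})$. Hence for every smooth function $\zeta$
\begin{equation}\label{parts}
\E[g\zeta]=\E[X^i\zeta_i]=\E[M^{ij}\zeta_{ij}].
\end{equation}
\end{lemma}

\begin{proof}
Since $\delta(N_i^\bullet)=A(u_i)$, we have
$\delta(M^{j\bullet})=\tau^{ji}A(u_i)-C^{jab}u_{ab}$. On the other hand
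$\p_i(Au-u)=A(u_i)-\p_i\tau^{ab}u_{ab}$. Multiplying this by $\tau^{ji}$ gives the same
expression.
\end{proof}

\begin{lemma}\label{dense}
The functions $g=A(A-1)u$, $u\in C_c^\infty(\R^n)$, are dense in the orthogonal complement of
the affine functions in $L^2(\mu)$.
\end{lemma}

\begin{proof}
They lie in this complement by \eqref{parts}. Since the metric is complete, all powers of $A$
are essentially self-adjoint on $C_c^\infty$ by Chernoff's theorem (\cite{Ch}, applied to
$d+d^*$ with the adjoint taken in $L^2(\mu)$). Let $\bar A$ be the closure of $A$. The graph
norms of $\bar A^2$ and $\bar A^2-\bar A$ are equivalent, so $C_c^\infty$ is a core for
$\bar A^2-\bar A$. It therefore suffices to show that every $w$ in the kernel of this operator
is affine. Take $u_l\in C_c^\infty$ with $u_l\to w$ and $A(A-1)u_l\to0$ in $L^2(\mu)$. By
\eqref{parts} with $\zeta=u_l$ we have $\E|D^2u_l|^2=\E[u_l\,A(A-1)u_l]\to0$. Thus $D^2w=0$ as
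a distribution.
\end{proof}

\begin{proposition}\label{bochner}
For every $u\in C_c^\infty(\R^n)$ we have
\begin{equation}\label{B1}
\E g^2=\E\,D^2V(X,X)+\E|H|^2,
\end{equation}
\begin{equation}\label{B2}
\E|H|^2\ge\E\,D^2V[M]+\E|H-N|^2+\tfrac12\E|DN|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The first formula is \eqref{comm} with $Y=Y'=X$. To prove the second, put $R=\E\,D^2V[M]$.
The integrands below are invariant under linear changes of coordinates, so we may compute each
of them at a point where $\tau$ is the identity matrix. At such a point put
$$T_{jkl}=u_{jkl},\qquad P_{jkl}=u_{ja}C^{akl},\qquad P'=P_{jkl}P_{ljk}.$$
The tensor $T$ is symmetric, $P$ is symmetric in its last two indices, and
$$\p_lN_j^k=T_{jkl}+P_{jkl},\qquad \p_kM^{jl}=T_{jkl}+P_{jkl}+P_{ljk}.$$

We apply \eqref{comm} to $Y=M^{j\bullet}$ and $Y'=N_j^\bullet$ and sum over $j$. By Lemma
\ref{div} the left hand side is $\E[X^j\delta(N_j^\bullet)]=\E\tr(HN)$. Hence
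\begin{equation}\label{cross}
\E\tr(HN)=R+\E\big[\,|T|^2+3\la T,P\ra+|P|^2+P'\,\big].
\end{equation}

Next we multiply \eqref{Atau} by $Q_{ab}=u_{ai}\tau^{ij}u_{jb}$ and integrate. The right hand
side gives $\E|N|^2-\E|P|^2-R$. The left hand side gives $\E[C^{abk}\p_kQ_{ab}]$, and at our
point
$$C^{abk}\p_kQ_{ab}=C^{abk}\big(2T_{aik}u_{ib}+u_{ai}C^{ijk}u_{jb}\big)=2\la T,P\ra+P'.$$
Hence
\begin{equation}\label{norm}
\E|N|^2=R+\E\big[\,2\la T,P\ra+|P|^2+P'\,\big].
\end{equation}
Since $|H|^2=|H-N|^2+2\tr(HN)-|N|^2$, it follows from \eqref{cross} and \eqref{norm} that
$$\E|H|^2=R+\E|H-N|^2+\E\big[\,2|T|^2+4\la T,P\ra+|P|^2+P'\,\big].$$

Let $S_{jkl}=\frac13(P_{jkl}+P_{klj}+P_{ljk})$ be the orthogonal projection of $P$ to the
symmetric tensors. Then
$$\la T,P\ra=\la T,S\ra,\qquad|S|^2=\tfrac13(|P|^2+2P'),\qquad|P-S|^2=\tfrac23(|P|^2-P').$$
Therefore the last integrand equals $2|T+S|^2+\frac12|P-S|^2$. This is at least
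$\frac12|DN|^2$, because $|DN|^2=|T+P|^2=|T+S|^2+|P-S|^2$.
\end{proof}

\section{The second variation of the minimal volume}

Let $\psi_0,\dots,\psi_d$ be smooth convex functions on $\R^n$ with bounded second derivatives,
and assume $D^2\psi_0\ge\varepsilon>0$. For $t\in\R^{d+1}$ define
$$\mathcal L(t)=\min_{\xi}\ \log\int_{\R^n}
\exp\Big(\xi\cdot y-\sum_{i=0}^d\psi_i(e^{t_i}y)\Big)dy .$$
The minimum point is nondegenerate, so $\mathcal L$ is smooth. By a change of variables
\begin{equation}\label{scale}
\mathcal L(t_0+s,\dots,t_d+s)=\mathcal L(t)-ns .
\end{equation}

We fix $t$, and to simplify the notation we write $\psi_i(y)$ for $\psi_i(e^{t_i}y)$. Let $\xi$
be the minimum point and put
$$V=\sum_i\psi_i-\xi\cdot y+\mathcal L(t),\qquad d\mu=e^{-V}dy .$$
By the choice of $\xi$ this probability measure is centered, so that sections 3 and 4 apply to
it. Since $\tau$ and $D^2\psi_i$ are bounded, \eqref{stein} and a cutoff give
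\begin{equation}\label{rho}
\rho_i:=-\frac{\p\mathcal L}{\p t_i}=\E[y\cdot\nabla\psi_i]=\E\,D^2\psi_i[\tau]\ge0,
\end{equation}
and $\sum_i\rho_i=n$ by \eqref{scale}.

\begin{proposition}\label{second}
For $z\in\R^{d+1}$ and $u\in C_c^\infty(\R^n)$ put
$$\Delta(z,u)=\sum_i\E\,D^2\psi_i[M-z_i\tau]+\E|H-N|^2+\tfrac12\E|DN|^2 .$$
Then
$$-\frac{d^2}{ds^2}\Big|_{s=0}\mathcal L(t+sz)\ge\inf_u\Delta(z,u).$$
In particular $\mathcal L$ is concave.
\end{proposition}

\begin{proof}
Put $F=\sum_iz_i\,y\cdot\nabla\psi_i$ and
$$G=\sum_iz_i^2\,\E\big[D^2\psi_i(y,y)+y\cdot\nabla\psi_i\big]
=\sum_iz_i^2\,\E\big[D^2\psi_i(y,y)+D^2\psi_i[\tau]\big].$$
Let $\Lambda(s,\xi)$ be the function whose minimum over $\xi$ is $\mathcal L(t+sz)$. At $s=0$
and at the minimum point we have
$$\Lambda_{ss}=\E(F-\E F)^2-G,\qquad\Lambda_{s\xi}=-\E[Fy],\qquad
\Lambda_{\xi\xi}=\E[y\otimes y].$$
The second derivative of the minimum is
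$\Lambda_{ss}-\Lambda_{s\xi}\Lambda_{\xi\xi}^{-1}\Lambda_{\xi s}$. This equals
$\E(F^\perp)^2-G$, where $F^\perp$ is the component of $F$ orthogonal to the affine functions.
Thus the variation of $\xi$ removes exactly the part of $F$ which is not covered by Lemma
\ref{dense}, and that lemma gives
$$-\frac{d^2}{ds^2}\Big|_{s=0}\mathcal L(t+sz)=\inf_u\big(G-2\E[gF]+\E g^2\big).$$
We have $\nabla F=\sum_iz_i(D^2\psi_i\,y+\nabla\psi_i)$. Using \eqref{parts} first for $F$ and
then for $\psi_i$ we get
$$\E[gF]=\sum_iz_i\,\E\big[D^2\psi_i(y,X)+\tr(D^2\psi_i\,M)\big].$$
We insert this, \eqref{B1} and \eqref{B2}, and use $D^2V=\sum_iD^2\psi_i$. The result is
$$G-2\E[gF]+\E g^2\ge\sum_i\E\,D^2\psi_i(X-z_iy,X-z_iy)+\Delta(z,u),$$
and the first sum is nonnegative.
\end{proof}

Now we pass to convex bodies. Fix a dense sequence $\theta_1,\theta_2,\dots$ in $S^{n-1}$ and a
smooth convex function $\psi$ on $\R$ which vanishes on $(-\infty,1]$, is positive on
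$(1,\infty)$, and is affine on $[2,\infty)$. Choose smooth convex functions $W_j$ with bounded
second derivatives which converge to $W$ locally uniformly and lie above one fixed affine
function. They are obtained by mollifying $\inf_{y'}(W(y')+j|y-y'|)$, and $W_j=0$ if $W=0$.
For $f\in C(S^{n-1})$ let $\mathcal L_j(f)$ be the value of $\mathcal L$ for the data
\begin{equation}\label{data}
\psi_0=W_j+\frac{|y|^2}j,\quad t_0=0,\qquad
\psi_i=j\,\psi(\theta_i\cdot y),\quad t_i=-f(\theta_i)\quad(1\le i\le j).
\end{equation}

\begin{lemma}\label{approx}
If $f_j\to f$ uniformly, then $\mathcal L_j(f_j)\to\log Z_\nu(K[f])$. The corresponding minimum
points converge to the minimum point $\xi$ for $K[f]$. The densities of the corresponding
measures $\mu_j$ are at most $Ce^{-|y|}$ for large $j$, and they converge almost everywhere to
$1_{K[f]}\,e^{\xi\cdot y-W}/Z_\nu(K[f])$.
\end{lemma}

\begin{proof}
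The sum $\sum_{i=1}^jj\,\psi(e^{-f_j(\theta_i)}\theta_i\cdot y)$ vanishes on any compact subset
of the interior of $K[f]$ for large $j$, and tends to $\infty$ outside $K[f]$. Finitely many
$\theta_i$ span $\R^n$ positively, so for large $j$ the sum is at least
$j\max(0,c|y|-C)$ with fixed $c,C>0$. By dominated convergence the volume functions converge
pointwise. Hence so do their minima and minimum points, and the assertions on $\mu_j$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Each $\mathcal L_j$ is concave on $C(S^{n-1})$ by Proposition \ref{second}. By Lemma
\ref{approx} the function $\log Z_\nu(K[f])$ is their pointwise limit.
\end{proof}

\section{Indecomposable convex bodies}

\begin{definition}
A convex body $K$ is indecomposable if it is not the sum of convex bodies lying in two
complementary nonzero subspaces.
\end{definition}

In this section $W=0$ and $K$ is centered and indecomposable. We consider a sequence of indices
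$j\to\infty$ and functions $f_j\to\log h_K$ uniformly. Let $\mu_j=e^{-V_j}dy$ be the measures of
Lemma \ref{approx}. They converge to the uniform probability measure $\mu$ on $K$. We add the
index $j$ to the objects of sections 3 and 4 which belong to $\mu_j$.

\begin{lemma}\label{gap}
Let $u_j\in C_c^\infty(\R^n)$ satisfy $\E_j|DN_j|^2\to0$ and $\E_j\tr N_j\to0$. Then
$\E_j|N_j|^2\to0$.
\end{lemma}

\begin{proof}
If not, we may pass to a subsequence and multiply $u_j$ by bounded constants so that
$\E_j|N_j|^2=1$. We translate $\varphi_j$ so that its minimum is at $0$. By Lemma \ref{compact}
we may assume that $\varphi_j$ converges locally uniformly to a moment potential $\varphi$ of
$\mu$. By Theorem \ref{exist}, $\varphi$ is smooth and $\nabla\varphi$ is a diffeomorphism onto
the interior of $K$.

We claim that $D^2\varphi_j\to D^2\varphi$ locally uniformly. By convexity
$\nabla\varphi_j\to\nabla\varphi$ locally uniformly. So for large $j$ the map $\nabla\varphi_j$
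sends a given ball into a fixed compact subset of the interior of $K$. There $V_j$ is a quadratic
polynomial, and it converges to $\log|K|$. By \eqref{MA}, $\det D^2\varphi_j$ is locally bounded
between positive constants. The section of $\varphi$ of height one at any point is bounded, so
the sections of $\varphi_j$ of height $1/2$ at that point are uniformly bounded. Caffarelli's
interior $C^{1,\beta}$ estimate (\cite{Ca2}) shows that the right hand side of \eqref{MA} is
locally uniformly H\"older continuous. His interior $C^{2,\beta}$ estimate (\cite{Ca1}) then
proves the claim.

Regard $N_j$ as a matrix valued function of $x$. By the claim, on every ball $N_j$ is bounded in
$L^2$ and its first derivatives tend to $0$ in $L^2$, the norms being Euclidean. Hence a
subsequence converges in $L^2_{\rm loc}$ to a constant matrix $N_\infty$. Since
$D^2\varphi_j\,N_j$ is symmetric, $N_\infty$ is self-adjoint for the inner product
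$D^2\varphi(x)$ for every $x$. Therefore $\R^n$ is the direct sum of the real eigenspaces of
$N_\infty$, and these are mutually orthogonal for every $D^2\varphi(x)$. It follows that
$\varphi$ is a sum of functions on the eigenspaces. Then $K$, which is the closure of
$\nabla\varphi(\R^n)$, is the sum of convex bodies in the dual subspaces. As $K$ is
indecomposable, $N_\infty=\kappa I$ for some $\kappa\in\R$.

It remains to see that the norm of $N_j$ does not escape to infinity. The gradients of the
functions $|N_j|=(\tr N_j^2)^{1/2}$ and $\tr N_j$ have norm at most $\sqrt n\,|DN_j|$. By
\eqref{poinc} the variances of both functions tend to $0$. Since $\E_j|N_j|^2=1$ and
$\E_j\tr N_j\to0$, we get $|N_j|\to1$ and $\tr N_j\to0$ in $L^2_{\rm loc}$. This says that
$n\kappa^2=1$ and $n\kappa=0$, a contradiction.
\end{proof}

\begin{proposition}\label{rigid}
Let $K$ be centered and indecomposable, and let $\zeta\in C(S^{n-1})$. If
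$s\mapsto\log Z(K[\log h_K+s\zeta])$ is affine on $[0,1]$, then $\zeta$ is constant on the
support of $V_K$.
\end{proposition}

\begin{proof}
The smooth concave functions $\ell_j(s)=\mathcal L_j(\log h_K+s\zeta)$ converge on $[0,1]$ to an
affine function. So $\ell_j'$ converges to a constant on $(0,1)$, and the integral of
$|\ell_j''|$ over any compact subinterval of $(0,1)$ tends to $0$. Passing to a subsequence we
find $s_j\to0$ with $\ell_j''(s_j)\to0$. We put $f_j=\log h_K+s_j\zeta$, use the data
\eqref{data} at $f_j$, and often omit the index $j$.

Let $z_0=\bar z_j$ and $z_i=\bar z_j-\zeta(\theta_i)$ for $i\ge1$, where the constant $\bar z_j$
is chosen so that $\sum_{i\ge0}\rho_iz_i=0$. Note that $|\bar z_j|\le\max|\zeta|$. By
\eqref{scale} the second derivative of $\mathcal L$ in the direction $z$ is $\ell_j''(s_j)$. So
by Proposition \ref{second} there are $u_j$ with $\Delta_j:=\Delta(z,u_j)\to0$.

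By \eqref{parts} with the test function $V$, and by \eqref{rho},
$$\E\tr H=\E[X^iV_i]=\E\tr(D^2V\,M)=\sum_i\E\tr\big(D^2\psi_i\,(M-z_i\tau)\big).$$
By the Cauchy-Schwarz inequality and $\sum_i\rho_i=n$, the last sum has absolute value at most
$(n\Delta_j)^{1/2}$. Since $\E|H-N|^2\le\Delta_j$, we get $\E\tr N\to0$. Now Lemma \ref{gap}
gives $\E|N|^2\to0$, and hence $\E|H|^2\to0$. By \eqref{B2} we obtain $\E\,D^2V[M]\to0$.
Therefore
\begin{equation}\label{var}
\sum_i\rho_iz_i^2=\sum_i\E\,D^2\psi_i[z_i\tau]\le2\,\E\,D^2V[M]+2\Delta_j\to0 .
\end{equation}

Let $m_j$ be the measure on $S^{n-1}$ with mass $\rho_i$ at $\theta_i$, $1\le i\le j$. By
\eqref{rho} and concavity, for $\eta\in C(S^{n-1})$ and $s\in\R$,
$$\mathcal L_j(f_j+s\eta)\le\mathcal L_j(f_j)+s\int\eta\,dm_j .$$
We let $j\to\infty$ using Lemma \ref{approx}, and then let $s\to0$ from both sides using Lemma
\ref{first}. This shows that $m_j$ converges weakly to $nV_K/|K|$. If $\bar z$ is a limit point
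of $\bar z_j$, then \eqref{var} gives $\int(\zeta-\bar z)^2dV_K=0$.
\end{proof}

\section{The logarithmic Minkowski problem}

In this section we first treat the case where only one of the two bodies is centered. The
remaining results of the introduction will follow from it.

\begin{proposition}\label{tangent}
Let $K$ be a centered convex body and $L$ any convex body. Then
\begin{equation}\label{tan}
\log Z(L)\le\log|K|+\frac n{|K|}\int\log\frac{h_L}{h_K}\,dV_K ,
\end{equation}
and equality holds if and only if $K$ and $L$ are as in \eqref{sum}.
\end{proposition}

\begin{proof}
Put $\zeta=\log(h_L/h_K)$. By Theorem \ref{thm1} the function $\log Z(K[\log h_K+s\zeta])$ is
concave in $s$. By Lemma \ref{first}, \eqref{tan} says that its value at $s=1$ lies below its
tangent line at $s=0$. This proves \eqref{tan}, and shows that equality holds exactly when the
function is affine on $[0,1]$.

Suppose that equality holds and that $K$ is indecomposable. By Proposition \ref{rigid},
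$h_L=c\,h_K$ on the support of $S_K$ for some $c>0$. Hence $L\subset cK$. The equality in
\eqref{tan} now reads $Z(L)=|cK|$, and $Z(L)\le|L|$. So $L=cK$.

In general write $K=K^1+\cdots+K^m$ with $K^a$ indecomposable in $E_a$, where
$\R^n=\bigoplus_aE_a$ and $n_a=\dim E_a$. A linear map applied to both bodies adds the same
constant to the two sides of \eqref{tan}. So we may assume that the $E_a$ are mutually
orthogonal. Each $K^a$ is centered, and
\begin{equation}\label{split}
\frac n{|K|}V_K=\sum_a\frac{n_a}{|K^a|}V_{K^a},
\end{equation}
where $V_{K^a}$ is a measure on $S^{n-1}\cap E_a$. Let $L^a$ be the orthogonal projection of $L$
to $E_a$. Then $h_L=h_{L^a}$ on $E_a$ and $L\subset\sum_aL^a$, so that
$$\log Z(L)\le\sum_a\log Z(L^a)
\le\sum_a\Big(\log|K^a|+\frac{n_a}{|K^a|}\int\log\frac{h_{L^a}}{h_{K^a}}\,dV_{K^a}\Big).$$
By \eqref{split} the last expression is the right hand side of \eqref{tan}. Thus equality in
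\eqref{tan} forces equality for each pair $(K^a,L^a)$, and so $L^a=c_aK^a$. It also forces
$Z(L)=|\sum_ac_aK^a|$. Since $L\subset\sum_ac_aK^a$ and $Z(L)\le|L|$, we get
$L=\sum_ac_aK^a$.

Conversely, under \eqref{sum} the body $L$ is centered, and by \eqref{split} both sides of
\eqref{tan} are equal to $\log|K|+\sum_an_a\log c_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $Z(L)=|L|$, the inequality \eqref{logM} and its cases of equality are given by Proposition
\ref{tangent}. By Theorem \ref{thm1}
$$|K_\lambda|\ge Z(K_\lambda)\ge Z(K)^{1-\lambda}Z(L)^\lambda=|K|^{1-\lambda}|L|^\lambda .$$
If equality holds, the concave function $s\mapsto\log Z(K_s)$ is affine on $[0,1]$. Then
equality holds in \eqref{tan}, and \eqref{sum} follows. Conversely assume \eqref{sum}. Using
only the directions $\theta$ which annihilate all but one of the $E_a$, we see that
$K_\lambda\subset\sum_ac_a^\lambda K^a$. The volume of the latter body is
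$|K|^{1-\lambda}|L|^\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose $V_K=V_L$. Comparing total masses gives $|K|=|L|$. Then \eqref{logM} for $(K,L)$ and for
$(L,K)$ shows that $\int\log(h_L/h_K)\,dV_K=0$. So equality holds in \eqref{logM}, and we get
\eqref{sum} with $\prod_ac_a^{n_a}=1$. The converse follows from \eqref{split} after a linear
change of coordinates.

Now let $0<p<1$ and $h_K^{1-p}S_K=h_L^{1-p}S_L$. By Jensen's inequality and \eqref{logM}
$$\frac{|L|}{|K|}=\frac1{|K|}\int\Big(\frac{h_L}{h_K}\Big)^pdV_K
\ge\exp\Big(\frac p{|K|}\int\log\frac{h_L}{h_K}\,dV_K\Big)\ge\Big(\frac{|L|}{|K|}\Big)^{p/n}.$$
Thus $|L|\ge|K|$, and by symmetry $|L|=|K|$. Then equality holds in Jensen's inequality, so
$h_L=h_K$ on the support of $S_K$. Hence $L\subset K$, and $L=K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We have $Z_\nu(K)=\nu(K)$, $Z_\nu(L)=\nu(L)$ and $Z_\nu\le\nu$. So the first inequality follows
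from Theorem \ref{thm1}. For the second we adapt an argument of \cite{LMNZ}.

We first show that $Z_\nu(sB)\ge s^nZ_\nu(B)$ for every convex body $B$ and $0<s\le1$. Let
$\xi_0$ be the minimum point for $B$, and let $\mu$ be the centered probability measure
$1_Be^{\xi_0\cdot y}\nu/Z_\nu(B)$. For any $\xi$
$$\int_{sB}e^{\xi\cdot y}d\nu
=s^nZ_\nu(B)\int\exp\big((s\xi-\xi_0)\cdot y+W(y)-W(sy)\big)d\mu .$$
We have $W(y)-W(sy)\ge(1-s)(W(y)-W(0))$ and $\int W\,d\mu\ge W(0)$. So the exponent has
nonnegative mean, and the last integral is at least $1$.

Put $a=\nu(K)^{p/n}$, $b=\nu(L)^{p/n}$, $\kappa=\lambda b/((1-\lambda)a+\lambda b)$ and
$$s^p=\Big(\frac{1-\lambda}{1-\kappa}\Big)^{1-\kappa}\Big(\frac\lambda\kappa\Big)^\kappa .$$
The inequality of arithmetic and geometric means gives $s\le1$ and
$K_{p,\lambda}\supset sK_\kappa$. Therefore
$$\nu(K_{p,\lambda})^{p/n}\ge Z_\nu(sK_\kappa)^{p/n}\ge s^pa^{1-\kappa}b^\kappa
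=(1-\lambda)a+\lambda b .\qedhere$$
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{compact}]
Put $a_j=\varphi_j(0)=\min\varphi_j$ and $w_j=\varphi_j^*+a_j\ge0$, where $\varphi_j^*$ is the
Legendre transform. Integration by parts gives
$$\int w_j\,d\mu_j=\int(x\cdot\nabla\varphi_j-\varphi_j+a_j)\,e^{-\varphi_j}dx\le n .$$
So the nonnegative convex functions $w_j$ are uniformly bounded on a ball around $0$. This
implies $\varphi_j\ge a_j+r|x|-C$ for some fixed $r>0$, and hence $a_j\le C$.

Since $\int|\nabla e^{-\varphi_j}|\,dx=\int|y|\,d\mu_j\le C$, the functions $e^{-\varphi_j}$ are
bounded in $W^{1,1}$, and so in $L^q$ for $q=(n+1)/n$. By convexity
$q\,\varphi_j(x/q)\le\varphi_j(x)+(q-1)a_j$. Thus
$e^{-(q-1)a_j}\le q^n\int e^{-q\varphi_j}dx$, and $a_j\ge-C$.

It follows that a subsequence of $e^{-\varphi_j}$ converges in $L^1$ and almost everywhere to
$e^{-\varphi}$, where $\varphi:\R^n\to(-\infty,\infty]$ is convex. On the interior of
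$\{\varphi<\infty\}$ we have $\varphi_j\to\varphi$ locally uniformly and
$\nabla\varphi_j\to\nabla\varphi$ almost everywhere. Hence $\nabla\varphi$ pushes
$e^{-\varphi}dx$ forward to $\mu$.

It remains to show that $\varphi$ is finite. This is clear if $D^2\varphi_j\le C$. In the other
case we use that $\int|\nabla\varphi_j|^2e^{-\varphi_j}dx$ is bounded. This gives
$e^{-\varphi_j}\nabla\varphi_j\to e^{-\varphi}\nabla\varphi$ in $L^1$. As $\mu$ has bounded
support, we get $e^{-\varphi}\in W^{1,1}$ and $|\nabla e^{-\varphi}|\le Ce^{-\varphi}$. So the
bounded function $e^{-\varphi}$ is Lipschitz, and by Gronwall's inequality it vanishes nowhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif}]
We follow the method of \cite{Ca3}. Let $\mu_R$ be the centered probability measure on the ball
$\{|y|\le R\}$ with density proportional to $e^{\xi_R\cdot y-V}$. By section 2, $\xi_R\to0$ as
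$R\to\infty$. Let $\varphi_R$ be its moment potential, with minimum at $0$. For $v\in\R^n$
consider
$$\sigma(x)=\varphi_R(x+v)+\varphi_R(x-v)-2\varphi_R(x).$$
By convexity $0\le\sigma(x)\le v\cdot(\nabla\varphi_R(x+v)-\nabla\varphi_R(x-v))$. The map
$\nabla\varphi_R$ is monotone and its image is the open ball. Hence
$\nabla\varphi_R(x)-Rx/|x|\to0$ as $|x|\to\infty$. So $\sigma$ tends to $0$ at infinity and has a
maximum point $x$.

At this point $\nabla\varphi_R(x\pm v)=\nabla\varphi_R(x)\pm w$ for some vector $w$, and
$$D^2\varphi_R(x+v)+D^2\varphi_R(x-v)\le2D^2\varphi_R(x).$$
Since $\log\det$ is concave and increasing, the second difference of the left hand side of
\eqref{MA} is nonpositive. This gives
$$\varepsilon|w|^2\le\sigma(x)\le2|v||w| .$$
Therefore $\sigma\le4|v|^2/\varepsilon$ everywhere, and $D^2\varphi_R\le4/\varepsilon$.

By Lemma \ref{compact} a subsequence of $\varphi_R$ converges to a moment potential $\varphi$ of
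$\mu$. By \eqref{MA} and the upper bound, $D^2\varphi_R$ is locally bounded below by a positive
constant. So the equation is locally uniformly elliptic, with uniformly Lipschitz right hand
side. By the interior $C^{2,\beta}$ estimate (\cite{Ca1}) and the Schauder estimates the
convergence is locally smooth. Thus $\varphi$ is smooth, $0<D^2\varphi\le4/\varepsilon$, and
$\nabla\varphi$ is a diffeomorphism onto an open convex set. This set has full $\mu$-measure, so
it is $\R^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} R. J. Berman and B. Berndtsson, Real Monge-Amp\`ere equations and K\"ahler-Ricci
solitons on toric log Fano varieties, Ann. Fac. Sci. Toulouse Math. 22 (2013), 649--711.

\bibitem{Bo} K. J. B\"or\"oczky, The logarithmic Minkowski conjecture and the $L_p$-Minkowski
problem, in Harmonic Analysis and Convexity, De Gruyter, 2023.

\bibitem{BK} K. J. B\"or\"oczky and P. Kalantzopoulos, Log-Brunn-Minkowski inequality under
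symmetry, Trans. Amer. Math. Soc. 375 (2022), 5987--6013.

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, The log-Brunn-Minkowski
inequality, Adv. Math. 231 (2012), 1974--1997.

\bibitem{BLYZ2} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, The logarithmic Minkowski
problem, J. Amer. Math. Soc. 26 (2013), 831--852.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn-Minkowski and
Pr\'ekopa-Leindler theorems, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{Ca1} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere
equation, Ann. of Math. 131 (1990), 135--150.

\bibitem{Ca2} L. A. Caffarelli, Some regularity properties of solutions of Monge Amp\`ere
equation, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{Ca3} L. A. Caffarelli, Monotonicity properties of optimal transportation and the FKG
and related inequalities, Comm. Math. Phys. 214 (2000), 547--563.

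\bibitem{CHLL} S. Chen, Y. Huang, Q.-R. Li and J. Liu, The $L_p$-Brunn-Minkowski inequality for
$p<1$, Adv. Math. 368 (2020), 107166.

\bibitem{Ch} P. R. Chernoff, Essential self-adjointness of powers of generators of hyperbolic
equations, J. Funct. Anal. 12 (1973), 401--414.

\bibitem{CEK} D. Cordero-Erausquin and B. Klartag, Moment measures, J. Funct. Anal. 268 (2015),
3834--3866.

\bibitem{EM} A. Eskenazis and G. Moschidis, The dimensional Brunn-Minkowski inequality in Gauss
space, J. Funct. Anal. 280 (2021), 108914.

\bibitem{FOW} A. Futaki, H. Ono and G. Wang, Transverse K\"ahler geometry of Sasaki manifolds and
toric Sasaki-Einstein manifolds, J. Differential Geom. 83 (2009), 585--635.

\bibitem{Kl} B. Klartag, Logarithmically-concave moment measures I, Lecture Notes in Math. 2116,
Springer, 2014, 231--260.

\bibitem{KM} A. V. Kolesnikov and E. Milman, Local $L^p$-Brunn-Minkowski inequalities for $p<1$,
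Mem. Amer. Math. Soc. 277 (2022), no. 1360.

\bibitem{LMNZ} G. Livshyts, A. Marsiglietti, P. Nayar and A. Zvavitch, On the Brunn-Minkowski
inequality for general measures with applications to new isoperimetric-type inequalities, Trans.
Amer. Math. Soc. 369 (2017), 8725--8742.

\bibitem{MSY} D. Martelli, J. Sparks and S.-T. Yau, The geometric dual of $a$-maximisation for
toric Sasaki-Einstein manifolds, Comm. Math. Phys. 268 (2006), 39--65.

\bibitem{NT} P. Nayar and T. Tkocz, A note on a Brunn-Minkowski inequality for the Gaussian
measure, Proc. Amer. Math. Soc. 141 (2013), 4027--4030.

\bibitem{OA} OpenAI, preprint on the logarithmic Brunn-Minkowski conjecture for origin-symmetric
convex bodies, 2026 (cited from memory).

\bibitem{Pu} E. Putterman, Equivalence of the local and global versions of the
$L^p$-Brunn-Minkowski inequality, J. Funct. Anal. 280 (2021), 108956.

\bibitem{Sa} C. Saroglou, Remarks on the conjectured log-Brunn-Minkowski inequality, Geom.
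Dedicata 177 (2015), 353--365.

\bibitem{Sch} R. Schneider, Convex Bodies: The Brunn-Minkowski Theory, second edition, Cambridge
University Press, 2014.

\bibitem{TZ} G. Tian and X. Zhu, A new holomorphic invariant and uniqueness of K\"ahler-Ricci
solitons, Comment. Math. Helv. 77 (2002), 297--325.

\bibitem{vH} R. van Handel, The local logarithmic Brunn-Minkowski inequality for zonoids,
Lecture Notes in Math. 2327, Springer, 2023, 355--379.

\bibitem{WZ} X.-J. Wang and X. Zhu, K\"ahler-Ricci solitons on toric manifolds with positive
first Chern class, Adv. Math. 188 (2004), 87--103.

\bibitem{XL} D. Xi and G. Leng, Dar's conjecture and the log-Brunn-Minkowski inequality,
J. Differential Geom. 103 (2016), 145--189.

\end{thebibliography}

\end{document}
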